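\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.9cm,top=3cm,bottom=3cm]{geometry}
\usepackage[colorlinks=true,allcolors=black]{hyperref}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\Red}{Red}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\sgn}{sgn}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{teo}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{oss}[equation]{Remark}

\title{Signed lengths and the isomorphism between\\standard and dual Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Resteghini showed that two conditions on the Hurwitz action imply that the
standard and dual Artin groups of a Coxeter system are isomorphic, and that both
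conditions pass to free products. We give a short proof of a stronger statement:
the two conditions, and the isomorphism, hold for every Coxeter system of finite
rank and every Coxeter element. The proof counts the inversions of the Coxeter
element with signs prescribed by a linear form. It also gives an explicit word
for each dual generator in the standard generators.
\end{abstract}

\tableofcontents

\section{Introduction}
Let $(W,S)$ be a Coxeter system of finite rank, $T$ its set of reflections and
$h=s_1\dots s_n$ a Coxeter element. There is a natural surjection $\Psi$ from the
standard Artin group $\Art(W,S)$ to the dual Artin group $\Art^*(W,T,h)$, which
has been conjectured to be injective. Injectivity is known for spherical
\cite{Bes03,BW02}, affine \cite{MS17,PS21}, free \cite{Bes06}, rank 3
\cite{DPS24} and extra-large \cite{OBr26} Artin groups. Resteghini \cite{Res24}
obtained further cases from a theorem on free products, which we reprove here.

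\subsection{Main results}
Write $\overline s_1,\dots,\overline s_n$ for the standard generators of
$\Art(W,S)$. The following two conditions were introduced in \cite{Res24}:
\begin{itemize}
\item $(W,(s_1,\dots,s_n))$ is \emph{well-stabilized} if the same braids fix
$(s_1,\dots,s_n)$ and $(\overline s_1,\dots,\overline s_n)$ under the Hurwitz
action;
\item $(W,T,h)$ is \emph{pan-transitive} if, for every $a\in[1,h]_T$, the reduced
$T$-words of $a$ form a single Hurwitz orbit.
\end{itemize}
The main theorem of that paper says that each condition passes from two Coxeter
systems, with Coxeter elements $h_1$ and $h_2$, to their free product with
Coxeter element $h_1h_2$, and that $\Psi$ is an isomorphism for the product when
the factors satisfy both \cite[Theorems 5.4, 5.5 and 5.12]{Res24}. We deduce it
(Theorem \ref{thm-final}) from two statements that hold for every $(W,S)$ and
every $h$.

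\vspace{8pt}
\noindent\textbf{Theorem \ref{thm-iso}.} The morphism $\Psi$ is an isomorphism,
and $(W,(s_1,\dots,s_n))$ is well-stabilized.

\vspace{8pt}
\noindent\textbf{Theorem \ref{thm-pan}.} $(W,T,h)$ is pan-transitive.
\vspace{8pt}

To our knowledge, Theorem \ref{thm-iso} is new in this generality. Theorem
\ref{thm-pan} was recently proved by Wegener \cite{Weg26}, and only our proof of
it is new.

\subsection{Techniques used}
The proof in \cite{Res24} lifts $[1,h]_T$ to loops in a punctured disk and
reconstructs how such a loop winds between the two free factors. The hardest part
of that proof can now be replaced by Wegener's theorem. This, however, is proved
by unfolding $W$ into a Coxeter group with labels in $\{2,3,\infty\}$ and
applying results of Hubery and Krause \cite{HK16} on exceptional modules over
hereditary algebras.

Our proofs of Theorems \ref{thm-iso} and \ref{thm-pan} need no loops, unfoldings
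or modules, and both come from one inequality. For a linear form $f$ on the span
of the roots, let $\ell_f(w)$ be the sum of the signs of $f$ on the inversions of
$w$. Clearly $\ell_f(h)\le n$. A factorization of $h$ into $n$ reflections splits
$\ell_f(h)$ into $n$ terms, and for suitable $f$ each term is at least $1$. The
resulting equalities determine all the signs, and using these signs as exponents
gives the inverse of $\Psi$. Another choice of $f$ shows that each $a\in[1,h]_T$
is a product of distinct Coxeter generators of a reflection subgroup, which gives
pan-transitivity.

Besides textbook facts on roots, these two proofs quote only Theorem
\ref{thm-hurwitz}, on products of distinct simple reflections, and Theorem
\ref{thm-dyer}, on reflection subgroups. Both are also starting points of
\cite{Weg26}.

\subsection{Structure of this paper}
Section \ref{sect-bg} collects the background. In Section \ref{sect-morph} we
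introduce signed lengths and prove Theorem \ref{thm-iso}. Section \ref{sect-pan}
contains the proof of Theorem \ref{thm-pan}. In Section \ref{sect-free} we return
to free products.

\subsection{Acknowledgements}
Several ingredients are borrowed. The signed lengths and signed lifts of Lemma
\ref{lemma-cocycle} are instances of Dyer's twisted length functions and Mikado
braids; see \cite{DG17,Gob17}. In spherical type, simple dual braids are known to
be Mikado braids \cite{DG17,BG17,LQ21}, with explicit formulas in
\cite{Gob18,DW26}. That fact suggested using such lifts to invert $\Psi$. The
triangularity of the Euler form in Lemma \ref{lemma-euler} is well known
\cite{HK16,Gob26}, and so is the argument for Proposition \ref{prop-psi}
\cite{Res24,OBr26}. The last step in the proof of Theorem \ref{thm-pan} also
appears in \cite[Section 3]{Weg26}. The proof of Proposition \ref{prop-stab},
which is a complement to the main results, follows \cite{Res24}.

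\section{Background}
\label{sect-bg}

\subsection{Standard and dual Artin groups}
Fix a Coxeter system $(W,S)$ with $S=\{s_1,\dots,s_n\}$. Let $m_{ij}$ be the
order of $s_is_j$, let $T$ be the set of conjugates of elements of $S$, and let
$h=s_1\dots s_n$. The numbering of $S$ is arbitrary, so $h$ is an arbitrary
Coxeter element. Write $[x|y]_m$ for the alternating product $xyx\dots$ of $m$
letters. The \emph{standard Artin group} $\Art(W,S)$ has generators
$\overline s_1,\dots,\overline s_n$ and a relation
$[\overline s_i|\overline s_j]_{m_{ij}}=[\overline s_j|\overline s_i]_{m_{ij}}$
for each $i<j$ with $m_{ij}<\infty$.

For a set $X$ of reflections and $w\in\langle X\rangle$, an \emph{$X$-word} for
$w$ is a tuple of elements of $X$ with product $w$. The shortest ones are called
\emph{reduced}; they have length $\len_X(w)$ and form the set $\Red_X(w)$. Put
\[[1,h]_T=\{a\in W:\ \len_T(a)+\len_T(a^{-1}h)=\len_T(h)\}.\]
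The \emph{dual Artin group} $\Art^*(W,T,h)$ has a generator $\{t\}$ for each
$t\in T\cap[1,h]_T$, and a relation
$\{t_1\}\dots\{t_k\}=\{t_1'\}\dots\{t_k'\}$ whenever $(t_1,\dots,t_k)$ and
$(t_1',\dots,t_k')$ are reduced $T$-words for the same element of $[1,h]_T$.

\subsection{The Hurwitz action and the morphism $\Psi$}
The braid group $\Br_k$, with its usual generators $\sigma_1,\dots,\sigma_{k-1}$,
acts on $k$-tuples of elements of any group: $\sigma_i$ replaces the entries
$(x,y)$ in positions $i,i+1$ by $(xyx^{-1},x)$, so that $\sigma_i^{-1}$ replaces
them by $(y,y^{-1}xy)$. This \emph{Hurwitz action} commutes with group morphisms
and preserves $\Red_T(w)$. Any entry can be moved to the left unchanged. Hence
the entries of a reduced $T$-word are pairwise distinct, and those of a reduced
$T$-word for $h$ lie in $[1,h]_T$.

\begin{teo}[{\cite[Lemma 2.1 and Theorem 1.3]{BDSW14}; see \cite{IS10} for $k=n$}]
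\label{thm-hurwitz}
In a Coxeter system of finite rank, let $w$ be a product of $k$ distinct simple
reflections. Then $\len_T(w)=k$, and $\Br_k$ acts transitively on $\Red_T(w)$.
\end{teo}

Let $(t_1,\dots,t_n)\in\Red_T(h)$. After cancellation, the dual relation between
this word and its image under $\sigma_i$ reads
$\{t_it_{i+1}t_i\}=\{t_i\}\{t_{i+1}\}\{t_i\}^{-1}$. Therefore, for every
$\tau\in\Br_n$,
\begin{equation}
\label{eqn-equiv}
\tau\cdot(t_1,\dots,t_n)=(t_1',\dots,t_n')\quad\Longrightarrow\quad
\tau\cdot(\{t_1\},\dots,\{t_n\})=(\{t_1'\},\dots,\{t_n'\}).
\end{equation}

\begin{prop}
\label{prop-psi}
The assignment $\overline s_i\mapsto\{s_i\}$ defines a surjective morphism
$\Psi:\Art(W,S)\to\Art^*(W,T,h)$.
\end{prop}
\begin{proof}
If a tuple has $(x,y)$ in positions $i,i+1$, then, by induction on $m\ge1$, its
image under $\sigma_i^m$ has $[x|y]_m[x|y]_{m-1}^{-1}$ in position $i+1$. This
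entry equals $y$ exactly when $[x|y]_m=[y|x]_m$. Now let $i<j$ and
$m=m_{ij}<\infty$. Moving $s_j$ to the left gives an element of $\Red_T(h)$ with
$(s_i,s_j)$ in positions $i,i+1$, and $\sigma_i^m$ does not change its entry in
position $i+1$. By \eqref{eqn-equiv} the same holds for the corresponding tuple
in $\Art^*(W,T,h)$, so $[\{s_i\}|\{s_j\}]_m=[\{s_j\}|\{s_i\}]_m$. Thus $\Psi$ is
well defined. By Theorem \ref{thm-hurwitz} and \eqref{eqn-equiv}, every generator
$\{t\}$ is an entry of some $\tau\cdot(\{s_1\},\dots,\{s_n\})$, so $\Psi$ is
surjective.
\end{proof}

\subsection{Roots and reflection subgroups}
We recall some facts from \cite[Chapter 5]{Hum90}. Let $V$ be the real vector
space with basis $\alpha_1,\dots,\alpha_n$ and symmetric bilinear form
$B(\alpha_i,\alpha_j)=-2\cos(\pi/m_{ij})$, where $\pi/\infty=0$. The group $W$
acts on $V$ preserving $B$, and the vectors $w(\alpha_i)$ are the \emph{roots}.
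For each root $\beta$, exactly one of $\pm\beta$ is \emph{positive}, meaning that
its coordinates are nonnegative. There is a bijection $t\mapsto\alpha_t$ from $T$
to the positive roots such that $\alpha_{s_i}=\alpha_i$,
$B(\alpha_t,\alpha_t)=2$ and
\[t(v)=v-B(\alpha_t,v)\,\alpha_t\qquad(v\in V).\]
For $f\in V^*$ and $w\in W$ we write $fw$ for $f\circ w$. Note that $ft=f$ if and
only if $f(\alpha_t)=0$.

Let $N(w)$ be the set of \emph{inversions} of $w$, that is, of positive roots
$\beta$ such that $w^{-1}(\beta)$ is not positive. The \emph{root sequence} of an
$S$-word $(u_1,\dots,u_r)$ consists of the roots
$\rho_j=u_1\dots u_{j-1}(\alpha_{u_j})$ for $1\le j\le r$. The root sequence of a
reduced $S$-word for $w$ lists $N(w)$ without repetition.

\begin{teo}[{\cite[Theorem 3.3 and Corollary 3.11]{Dye90}; see also \cite{Deo89}}]
\label{thm-dyer}
Let $W'$ be a subgroup of $W$ generated by finitely many reflections. There is a
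finite set $S'\subseteq T$ such that $(W',S')$ is a Coxeter system with set of
reflections $T\cap W'$, and
\[\len_{S'}(w)=|\{t\in T\cap W':\ \alpha_t\in N(w)\}|\qquad\text{for all }w\in W'.\]
\end{teo}

\subsection{The Euler form}
The \emph{Euler form} is the bilinear form $E$ on $V$ for which
$E(\alpha_i,\alpha_j)$ equals $B(\alpha_i,\alpha_j)$ if $i<j$, equals $1$ if
$i=j$, and equals $0$ if $i>j$. Thus $E(u,v)+E(v,u)=B(u,v)$. For $t\in T$ put
$e_t=E(\alpha_t,\cdot)\in V^*$. Then
\[e_t(\alpha_t)=1,\qquad e_t\,t=e_t-B(\alpha_t,\cdot)=-E(\cdot,\alpha_t).\]

\begin{lemma}
\label{lemma-euler}
Let $(t_1,\dots,t_n)\in\Red_T(h)$, and put $w_i=t_1\dots t_{i-1}$ and
$\gamma_i=w_i(\alpha_{t_i})$. Then:
\begin{enumerate}
\item $e_{t_j}(\alpha_{t_i})=0$ for $i<j$, and hence $e_{t_j}w_i=e_{t_j}$ for
$i\le j$;
\item $e_{t_j}(\gamma_i)$ equals $1$ if $i=j$, and $0$ otherwise.
\end{enumerate}
\end{lemma}
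\begin{proof}
The vanishing in statement 1 holds for $(s_1,\dots,s_n)$, so by Theorem
\ref{thm-hurwitz} it suffices to show that $\sigma_i^{\pm1}$ preserves it. Put
$\alpha=\alpha_{t_i}$ and $\beta=\alpha_{t_{i+1}}$. The two moves replace
$(\alpha,\beta)$ by $(\pm t_i(\beta),\alpha)$ and by $(\beta,\pm t_{i+1}(\alpha))$.
The new roots lie in the span of $\alpha$ and $\beta$, so only the condition
between positions $i$ and $i+1$ needs checking. Indeed,
\[E(\alpha,t_i(\beta))=E(t_{i+1}(\alpha),\beta)=E(\alpha,\beta)-B(\alpha,\beta)=-E(\beta,\alpha)=0.\]

For $i\le j$, statement 2 follows from statement 1. The form
$e_{t_j}w_{j+1}=e_{t_j}t_j=-E(\cdot,\alpha_{t_j})$ vanishes on $\alpha_{t_i}$ for
all $i>j$, so it is fixed by $t_{j+1},\dots,t_n$. Hence
$e_{t_j}(\gamma_i)=-E(\alpha_{t_i},\alpha_{t_j})=0$ for $i>j$.
\end{proof}

\section{A morphism from the dual Artin group to the standard Artin group}
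\label{sect-morph}

\subsection{Signed lengths and signed lifts}
Call $f\in V^*$ \emph{generic} if it vanishes on no root. There are countably
many roots, so generic forms are dense. Given an $S$-word
$\mathbf u=(u_1,\dots,u_r)$ with root sequence $\rho_1,\dots,\rho_r$, put
\[\ell_f(\mathbf u)=\sum_{j=1}^r\sgn f(\rho_j),\qquad
M_f(\mathbf u)=\overline u_1^{\,\sgn f(\rho_1)}\dots\overline u_r^{\,\sgn f(\rho_r)}\in\Art(W,S).\]
We define $\ell_f$ for all $f$, with $\sgn0=0$, and $M_f$ only for generic $f$.

\begin{lemma}
\label{lemma-cocycle}
Both $\ell_f(\mathbf u)$ and $M_f(\mathbf u)$ depend only on $f$ and on the
element $u_1\dots u_r$ of $W$. For $v,w\in W$ we have
\[\ell_f(vw)=\ell_f(v)+\ell_{fv}(w),\qquad M_f(vw)=M_f(v)\,M_{fv}(w).\]
\end{lemma}
\begin{proof}
The two formulas hold for concatenation of words, by definition. It is therefore
enough to show that every $\ell_f$ and every $M_f$ is trivial on the defining
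relators of $W$. This is clear for $(s,s)$, whose root sequence is
$\alpha_s,-\alpha_s$.

Consider the word $(s_i,s_j,\dots,s_i,s_j)$ of length $2m$, where $i\ne j$ and
$m=m_{ij}<\infty$. Its root sequence runs, in cyclic order, through the vertices
of a regular $2m$-gon centered at the origin of the Euclidean plane spanned by
$\alpha_i,\alpha_j$. Opposite vertices cancel in $\ell_f$. A generic $f$ is
positive on $m$ cyclically consecutive vertices and negative on the others. So
the word defining $M_f$ is a cyclic permutation of $[x|y]_m[y|x]_m^{-1}$, where
$\{x,y\}=\{\overline s_i,\overline s_j\}$, and it is trivial in $\Art(W,S)$.
\end{proof}

In particular, $\ell_f(w)=\sum_{\beta\in N(w)}\sgn f(\beta)$, and
$\ell_f(h)\le n$ for every $f$.

\begin{lemma}
\label{lemma-pairs}
Let $t\in T$. The set $N(t)$ consists of $\alpha_t$ and of disjoint pairs
$\{\beta,\beta^*\}$, where $\beta^*=-t(\beta)$, and each sum $\beta+\beta^*$ is a
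positive multiple of $\alpha_t$. Moreover, for $f\in V^*$:
\begin{enumerate}
\item if $f(\alpha_t)=0$, then $\ell_f(t)=0$;
\item if $f(\alpha_t)>0$, then $\ell_f(t)\ge1$, with equality only if
$f(\beta)f(\beta^*)<0$ for every pair.
\end{enumerate}
\end{lemma}
\begin{proof}
A root $\beta$ lies in $N(t)$ if and only if $\beta$ and $\beta^*$ are both
positive, so $\beta\mapsto\beta^*$ is an involution of $N(t)$. We have
$\beta+\beta^*=B(\alpha_t,\beta)\alpha_t$, and the coefficient is positive because
the three roots are. In particular $\alpha_t$ is the only fixed point. If
$f(\alpha_t)=0$, then $f(\beta^*)=-f(\beta)$, which gives statement 1. If
$f(\alpha_t)>0$, then $f$ is positive on at least one member of each pair. So each
pair contributes at least $0$ to $\ell_f(t)$, and it contributes $0$ only if $f$
is negative on the other member.
\end{proof}

\subsection{The inverse of $\Psi$}
For each $t\in T\cap[1,h]_T$ choose, once and for all, a reduced $S$-word
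$(u_1,\dots,u_r)$ for $t$. Let $\rho_1,\dots,\rho_r$ be its root sequence, and
define
\begin{equation}
\label{eqn-theta}
\theta(t)=\overline u_1^{\,\varepsilon_1}\dots\overline u_r^{\,\varepsilon_r}\in\Art(W,S),
\qquad
\varepsilon_j=\begin{cases}\phantom{-}1&\text{if }e_t(\rho_j)>0,\\-1&\text{if }e_t(\rho_j)\le0.\end{cases}
\end{equation}
Since $e_t(\alpha_t)=1$, we have $\theta(s_i)=\overline s_i$.

\begin{prop}
\label{prop-key}
For every $(t_1,\dots,t_n)\in\Red_T(h)$ we have
$\theta(t_1)\dots\theta(t_n)=\overline s_1\dots\overline s_n$.
\end{prop}
\begin{proof}
With $w_i$ and $\gamma_i$ as in Lemma \ref{lemma-euler}, consider the open convex
cone
\[C=\{f\in V^*:\ f(\gamma_i)>0\text{ for all }i\}.\]
By that lemma, $C$ contains every combination of $e_{t_1},\dots,e_{t_n}$ with
positive coefficients. So $C$ is nonempty, and each $e_{t_i}$ lies in its closure.
For $f\in C$ we have $(fw_i)(\alpha_{t_i})=f(\gamma_i)>0$, so Lemmas
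\ref{lemma-cocycle} and \ref{lemma-pairs} give
\[n\ \ge\ \ell_f(h)\ =\ \sum_{i=1}^n\ell_{fw_i}(t_i)\ \ge\ n.\]
Hence $\ell_f(h)=n$ and $\ell_{fw_i}(t_i)=1$, for all $i$ and all $f\in C$.

Fix $i$ and a pair $\{\beta,\beta^*\}$ in $N(t_i)$. By Lemma \ref{lemma-pairs},
$(fw_i)(\beta)$ and $(fw_i)(\beta^*)$ are nonzero and of opposite signs for every
$f\in C$. As $C$ is connected, we can name the two roots so that
\[(fw_i)(\beta)>0>(fw_i)(\beta^*)\qquad\text{for all }f\in C.\]
Let $f$ tend to $e_{t_i}$. Since $e_{t_i}w_i=e_{t_i}$, we get
$e_{t_i}(\beta^*)\le0$. Since $e_{t_i}(\beta+\beta^*)>0$, we also get
$e_{t_i}(\beta)>0$. On the remaining root $\alpha_{t_i}$ of $N(t_i)$, both $fw_i$
and $e_{t_i}$ are positive. Thus, for $f\in C$, the forms $fw_i$ and $e_{t_i}$ are
positive on exactly the same elements of $N(t_i)$.

Now take a generic $f\in C$. We have just shown that
$M_{fw_i}(t_i)=\theta(t_i)$. Since $\ell_f(h)=n$, the form $f$ is positive on the
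root sequence of $(s_1,\dots,s_n)$. By Lemma \ref{lemma-cocycle},
\[\overline s_1\dots\overline s_n=M_f(h)=M_{fw_1}(t_1)\dots M_{fw_n}(t_n)=\theta(t_1)\dots\theta(t_n).\qedhere\]
\end{proof}

\begin{teo}
\label{thm-iso}
The morphism $\Psi$ is an isomorphism, with inverse $\{t\}\mapsto\theta(t)$, and
$(W,(s_1,\dots,s_n))$ is well-stabilized.
\end{teo}
\begin{proof}
Let $(t_1,\dots,t_k)$ and $(t_1',\dots,t_k')$ be reduced $T$-words for
$a\in[1,h]_T$. Append the same reduced $T$-word for $a^{-1}h$ to both, apply
Proposition \ref{prop-key}, and cancel. This gives
$\theta(t_1)\dots\theta(t_k)=\theta(t_1')\dots\theta(t_k')$. So
$\{t\}\mapsto\theta(t)$ defines a morphism
$\Theta:\Art^*(W,T,h)\to\Art(W,S)$. The composite $\Theta\circ\Psi$ fixes every
$\overline s_i$, and $\Psi$ is surjective, so $\Theta$ is the inverse of $\Psi$.

A braid fixing $(s_1,\dots,s_n)$ fixes $(\{s_1\},\dots,\{s_n\})$ by
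\eqref{eqn-equiv}, and therefore fixes its image
$(\overline s_1,\dots,\overline s_n)$ under $\Theta$. The converse follows by
applying the projection $\Art(W,S)\to W$.
\end{proof}

\begin{oss}
As an example, let $n=3$, let $m_{ij}=\infty$ for $i\ne j$, and let
$t=s_1s_3s_2s_3s_1$. Then $\alpha_t=6\alpha_1+\alpha_2+2\alpha_3$, and $e_t$ takes
the values $6,0,1,2,0$ on the root sequence. So
$\theta(t)=\overline s_1\overline s_3^{\,-1}\overline s_2\overline s_3\overline s_1^{\,-1}$.
As expected, this is the second entry of
$\sigma_2\sigma_1\sigma_2^{-1}\cdot(\overline s_1,\overline s_2,\overline s_3)$.
\end{oss}

\section{The pan-transitive condition}
\label{sect-pan}
An element of $[1,h]_T$ need not be a Coxeter element of a parabolic subgroup
\cite[Example 5.7]{HK16}, so Theorem \ref{thm-hurwitz} does not apply to it
directly. We use the inequality $\ell_f(h)\le n$ again, to show that the theorem
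does apply inside a reflection subgroup.

\begin{teo}
\label{thm-pan}
$(W,T,h)$ is pan-transitive.
\end{teo}
\begin{proof}
Let $(t_1,\dots,t_k)$ and $(t_1',\dots,t_k')$ be reduced $T$-words for
$a\in[1,h]_T$, and let $W'$ be the subgroup generated by the entries of both.
Choose $(t_{k+1},\dots,t_n)\in\Red_T(a^{-1}h)$, which completes each of them to an
element of $\Red_T(h)$. Define $w_i$ and $\gamma_i$ from $(t_1,\dots,t_n)$ as in
Lemma \ref{lemma-euler}, and put
\[f=e_{t_{k+1}}+\dots+e_{t_n}.\]
By Lemma \ref{lemma-euler}, applied to both completed words, $f$ vanishes on
$\alpha_{t_i}$ and $\alpha_{t_i'}$ for $i\le k$, while $f(\gamma_i)=1$ for $i>k$.
In particular $W'$ fixes $f$, so $f(\alpha_t)=0$ for all $t\in T\cap W'$. By
Lemmas \ref{lemma-cocycle} and \ref{lemma-pairs},
\[\ell_f(a)=\ell_f(t_1)+\dots+\ell_f(t_k)=0.\]

Define $g\in V^*$ by $g(\alpha_j)=f(\alpha_j)+\varepsilon$ for all $j$. Take
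$\varepsilon>0$ so small that $g$ has the same sign as $f$ on
$\gamma_{k+1},\dots,\gamma_n$ and on the finite set $N(a)\setminus\ker f$. Since
$g$ is positive on $N(a)\cap\ker f$, we have
$\ell_g(a)=\ell_f(a)+|N(a)\cap\ker f|=|N(a)\cap\ker f|$. Lemmas
\ref{lemma-cocycle} and \ref{lemma-pairs} now give
\[n\ \ge\ \ell_g(h)\ =\ \ell_g(a)+\sum_{i=k+1}^n\ell_{gw_i}(t_i)\ \ge\ |N(a)\cap\ker f|+n-k.\]
With $S'$ as in Theorem \ref{thm-dyer}, it follows that
\[k=\len_T(a)\le\len_{S'}(a)\le|N(a)\cap\ker f|\le k.\]

So $a=r_1\dots r_k$ with $r_i\in S'$. The $r_i$ are distinct, because they form a
reduced $T$-word. By Theorem \ref{thm-hurwitz} for $(W',S')$, the reduced
$(T\cap W')$-words for $a$ form one Hurwitz orbit, and the two given words are
among them.
\end{proof}

\section{Free products}
\label{sect-free}
Let $(W_1,S_1)$ and $(W_2,S_2)$ be Coxeter systems with $S_1=\{s_1,\dots,s_k\}$
and $S_2=\{s_{k+1},\dots,s_n\}$. Let $T_1,T_2$ be their sets of reflections, and
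put $h_1=s_1\dots s_k$ and $h_2=s_{k+1}\dots s_n$.

\subsection{Proof of the main results}
\begin{teo}
\label{thm-final}
Let $W$ be $W_1*W_2$ or $W_1\times W_2$, with $S=S_1\sqcup S_2$ and $h=h_1h_2$.
\begin{enumerate}
\item If $(W_1,(s_1,\dots,s_k))$ and $(W_2,(s_{k+1},\dots,s_n))$ are
well-stabilized, then $(W,(s_1,\dots,s_n))$ is well-stabilized.
\item If $(W_1,T_1,h_1)$ and $(W_2,T_2,h_2)$ are pan-transitive, then $(W,T,h)$ is
pan-transitive.
\item If both hypotheses hold, then $\Psi:\Art(W,S)\to\Art^*(W,T,h)$ is an
isomorphism.
\end{enumerate}
The three conclusions remain true without the hypotheses, and for every ordering
of $S$.
\end{teo}
\begin{proof}
$(W,S)$ is a Coxeter system of finite rank, so Theorems \ref{thm-iso} and
\ref{thm-pan} apply.
\end{proof}

\subsection{The stabilizers}
Let $W=W_1*W_2$, so that $\Art(W,S)=A_1*A_2$ with $A_i=\Art(W_i,S_i)$. Let $H$ and
$\overline H$ be the Hurwitz stabilizers of $(s_1,\dots,s_n)$ and
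$(\overline s_1,\dots,\overline s_n)$, and define $H_i$ and $\overline H_i$
likewise for the factors. We regard $\Br_k\times\Br_{n-k}$ as the subgroup of
$\Br_n$ generated by the $\sigma_i$ with $i\ne k$.

In \cite[Theorem 5.4]{Res24}, statement 1 above is derived from a formula for
these stabilizers. We did not need that formula, but we prove it for completeness
by a condensed form of Resteghini's argument. The following classical facts are
used \cite{Art47,Bes06}. Let $F$ be the free group on $x_1,\dots,x_n$. Then
$\Br_n$ acts freely and transitively on the $n$-tuples of conjugates of generators
whose product is $x_1\dots x_n$. Moreover, under the usual identification of $F$
with the fundamental group of an $n$-punctured disk based at a boundary point,
each entry of such a tuple is represented by a simple loop.

\begin{prop}
\label{prop-stab}
$H=H_1\times H_2$ and $\overline H=\overline H_1\times\overline H_2$.
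\end{prop}
\begin{proof}
The group $\Br_k\times\Br_{n-k}$ acts separately on the first $k$ and the last
$n-k$ entries, and $H=\overline H$. So it suffices to show that every
$\tau\in\overline H$ lies in $\Br_k\times\Br_{n-k}$. Put
$(r_1,\dots,r_n)=\tau\cdot(x_1,\dots,x_n)$. The morphism $F\to A_1*A_2$ given by
$x_j\mapsto\overline s_j$ sends $r_i$ to $\overline s_i$.

Let $\delta$ be an arc, starting at the base point, that cuts the disk into two
halves with fundamental groups $F'=\langle x_1,\dots,x_k\rangle$ and
$F''=\langle x_{k+1},\dots,x_n\rangle$. Represent $r_i$ by a simple loop
transverse to $\delta$ with as few crossings as possible, not counting the base
point. Suppose there is a crossing. The crossings cut the loop into at least two
arcs, lying alternately in the two halves. Joining their ends to the base point
along $\delta$ writes $r_i$ as an alternating product of elements of $F'$ and
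$F''$.

Each arc, together with the segment of $\delta$ between its ends, bounds a disk.
Each such disk contains a puncture: otherwise we could push an innermost arc
enclosing no puncture across $\delta$, and reduce the number of crossings. The
exponent sum of each factor is, up to sign, the number of punctures in its disk.
So each factor has nontrivial image in $A_1$ or $A_2$. Then $\overline s_i$ has a
normal form of length at least $2$ in $A_1*A_2$, which is false.

Thus $r_i\in F'\cup F''$, and its image $\overline s_i$ shows that $r_i\in F'$ for
$i\le k$ and $r_i\in F''$ for $i>k$. Applying the retraction $F\to F'$, we see
that $r_1,\dots,r_k$ are conjugates in $F'$ of generators of $F'$, with product
$x_1\dots x_k$. The analogous statement holds in $F''$. By transitivity in $F'$
and $F''$, some element of $\Br_k\times\Br_{n-k}$ sends $(x_1,\dots,x_n)$ to
$(r_1,\dots,r_n)$. Since the action is free, this element is $\tau$.
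\end{proof}

\subsection{Applications}
\begin{cor}
Up to isomorphism, the dual Artin group of a Coxeter system of finite rank does
not depend on the Coxeter element.
\end{cor}
\begin{proof}
By Theorem \ref{thm-iso}, it is always isomorphic to $\Art(W,S)$.
\end{proof}

\begin{oss}
Two cases are left open in \cite{Res24}: the Coxeter elements of a free product
that are not products of Coxeter elements of the factors, and the right-angled
group defined by the path on four vertices. Theorems \ref{thm-iso} and
\ref{thm-pan} cover both.
\end{oss}

\end{document}
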